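\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Qp}{\overline{\mathbb Q}_p}
\newcommand{\Zp}{\overline{\mathbb Z}_p}
\newcommand{\one}{\mathbf 1}
\newcommand{\m}{\mathfrak m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bX}{\mathbf X}
\newcommand{\bY}{\mathbf Y}
\newcommand{\sD}{\mathsf D}
\DeclareMathOperator{\Hom}{Hom}
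\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ptr}{ptr}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[The exponent of a semisimple Hopf algebra]{The Exponent of a Semisimple Hopf Algebra Divides Twice Its Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The exponent of a semisimple Hopf algebra is the period of its Sweedler powers, and also of its Frobenius--Schur indicators. Kashina conjectured that the exponent divides the dimension, as it does for finite groups, and Etingof and Gelaki proved that it divides the cube of the dimension. In this paper, we show that in characteristic zero the exponent always divides twice the dimension. This proves the conjecture at every odd prime and leaves open a single factor of $2$. The same bound holds for exponents twisted by an automorphism. The proof constructs $p$-adic integral structures on the representation category and shows that the dimension annihilates the K\"ahler differential of every eigenvalue of the Drinfeld element.
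\end{abstract}
\maketitle

\section{Introduction}

By Lagrange's theorem, every element of a finite group $G$ satisfies $g^{|G|}=1$. In a Hopf algebra $H$, the role of the $m$-th power is played by the Sweedler power $h^{[m]}=\sum h_1h_2\cdots h_m$. When $H$ is semisimple over a field of characteristic zero, its \emph{exponent} $\exp(H)$ is the least $m\ge1$ such that $h^{[m]}=\varepsilon(h)1$ for all $h$. Kashina conjectured that $\exp(H)$ divides $\dim H$ \cite{Kas}.

This conjecture is closely tied to the Frobenius--Schur indicators of Linchenko and Montgomery \cite{LM}, which are the values of characters on the Sweedler powers of the integral. Etingof and Gelaki identified $\exp(H)$ with the order of the Drinfeld element of the double and proved that it divides $(\dim H)^3$ \cite{EG99}. To our knowledge, this is still the best general bound in the literature. Kashina, Sommerh\"auser, and Zhu used indicators to show that the exponent and the dimension have the same prime divisors \cite{KSZ}. For group-theoretical Hopf algebras, the bound was improved by Natale \cite{Nat} and by Ng and Schauenburg \cite{NS}, and Li has recently proved the conjecture for this class \cite{Li}. In another direction, Sage and Vega have introduced indicators \cite{SV1} and exponents \cite{SV2} twisted by an automorphism, and the same divisibility question arises for these.

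Our main result makes no assumption on the structure of $H$.

\begin{theorem}\label{main}
Let $H$ be a semisimple Hopf algebra over a field of characteristic zero. Then $\exp(H)$ divides $2\dim H$.
\end{theorem}

Thus Kashina's conjecture is true at every odd prime. We have not been able to remove the factor $2$; see Remark~\ref{two}.

The idea is to measure the order of a root of unity $\theta$ by the annihilator of its K\"ahler differential $d\theta$, as in Fontaine's work on finite group schemes \cite{Fon}. Suppose first that $H$ has a Hopf order. The counits of the integrals of this order and of its dual generate ideals $(\alpha)$ and $(\beta)$ with $\alpha\beta=\dim H$ \cite{Lar}. Averaging with the first integral extends the derivation $\alpha d$ to the tensor category of lattices. Averaging with the second shows that $\alpha\beta\,d\theta=0$ for each eigenvalue $\theta$ of the Drinfeld element. However, Cuadra and Meir have shown that Hopf orders need not exist \cite{CM}, and most of our work goes into building a substitute.

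Definitions are collected in Section~\ref{def}. In the next section, we show that the link invariants of the double are $p$-adic integers. In Section~\ref{norms}, we use this to put norms on the morphisms between modules over the double and to construct a projective object. In Section~\ref{selfdual}, the norms are extended to $H$-linear maps and to all linear maps (Theorem~\ref{model}). The averaging argument is carried out in Section~\ref{derivative} (Theorem~\ref{dtheta}). In the final section, we deduce Theorem~\ref{main} and apply it to twisted indicators.

\section{Definitions}\label{def}

Let $N=\dim H$ and fix a prime $p$. After extending scalars, $H$ is defined over $\overline{\mathbb Q}$ \cite{Ste}, so we may regard it as a Hopf algebra over $\Qp$ or over any larger field.

Fix a nonprincipal ultrafilter on $\mathbb N$. Let $K$ be the ring of bounded sequences in $\Qp$ modulo those which tend to zero along the ultrafilter. This is an algebraically closed, spherically complete valued field with $|K^\times|=\mathbb R_{>0}$ \cite[Chapter 3]{Rob}. Its valuation ring $O$ is henselian, and the residue field $O/\m$ is algebraically closed. We write $\equiv$ for congruence modulo $\m$, and $\pi^t$ for an element of absolute value $e^{-t}$.

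All seminorms are ultrametric. A norm on a finite-dimensional $K$-space has an orthonormal basis, so its unit ball is a free $O$-module, and the Hahn--Banach theorem holds. An $O$-submodule $L$ which spans such a space has a \emph{gauge}, namely the seminorm $x\mapsto\inf\{|a|:x\in aL\}$.

Let $\cZ=\Rep(D(H))$, viewed as the center of $\Rep(H)$. For $V\in\cZ$, the braiding $c_{V,U}:V\otimes U\to U\otimes V$ is natural with respect to all $H$-linear maps in $U$. The antipode is an involution, so the usual evaluation and coevaluation maps are module maps, and categorical traces are ordinary traces. We write $\ptr_U$ for the partial trace over a last tensor factor $U$. The category $\cZ$ is modular, with twist $\theta_V=\ptr_V(c_{V,V})$. The order of $\theta$ is finite and equal to $\exp(H)$ \cite{EG99}. We will also use the following consequence of modularity \cite[Section 3.1]{BK}: the sum over simple objects $Y$ of $\dim Y$ times a $Y$-colored loop around $X$ is $N^2$ times the projection of $X$ onto its invariants.

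We take one \emph{letter} for each simple object of $\cZ$, together with a formal dual letter. A \emph{word} is a tensor product of letters, and $\one$ is the empty word. Finite direct sums of words are also allowed, with the maximum norm on matrices of morphisms. A \emph{tangle} is a morphism between words built from braidings, their inverses, and the evaluations and coevaluations between a letter and its formal dual.

\begin{definition}
A \emph{norm on $\cZ$} is a family of seminorms on the spaces $\Hom_{\cZ}(X,Y)$, for words $X$ and $Y$, such that $\|fg\|\le\|f\|\|g\|$ and $\|f\otimes g\|\le\|f\|\|g\|$, tangles have norm at most $1$, and the norm on $\End(\one)=K$ is the absolute value.
\end{definition}

Braidings are then isometries, and so are the duality isomorphisms which bend a strand between the source and the target. For $f:X\to Y$, we set
\[
|f|_*=\sup\{|\tr(gf)| : g:Y\to X,\ \|g\|\le1\}.
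\]
Since $|f|_*\le\|f\|$ and the trace pairing is nondegenerate, the seminorms are norms.

\section{Link invariants}\label{links}

In this section, we work over $\Qp$ and prove the following.

\begin{proposition}\label{integral}
Every closed tangle has its value in $\Zp$.
\end{proposition}

We use the theory of pluriharmonic maps to buildings, due to Gromov and Schoen \cite{GS}, in the following form \cite{Kat,Eys}; see also \cite{BBT}.

\begin{theorem}\label{spectral}
Let $F$ be a finite extension of $\mathbb Q_p$. An $F$-local system $\cV$ of rank $r$ on a smooth complex projective variety $Y$ determines sections $s_k(\cV)\in H^0(Y,\Sym^k\Omega^1_Y)$ for $k\ge1$. Near a general point, these are the power sums of $r$ holomorphic one-forms. They depend only on the semisimplification of $\cV$, are additive on direct sums, and commute with pullback along morphisms of smooth projective varieties. They all vanish if and only if the semisimplification of $\cV$ has bounded monodromy.
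\end{theorem}

The one-forms are the $(1,0)$-parts of the differentials of the apartment coordinates of the harmonic map. Symmetric differentials are used to prove integrality in \cite{BKT}, and the idea of combining harmonic theory with factorization comes from Godfard's work on conformal blocks \cite{God}.

\begin{proof}[Proof of Proposition~\ref{integral}]
Up to twists, a closed tangle is the closure of a braid, and some power of this braid is pure. It is therefore enough to show that pure braids act on $\Hom(X_\infty,X_0\otimes\cdots\otimes X_m)$ with eigenvalues of absolute value $1$, for all objects $X_i$. This action defines a local system $\cV$ on the space $U$ of tuples $(t,z_1,\dots,z_m)$ of distinct complex numbers, where $t$ carries the label $X_0$.

By Selberg's lemma, $U$ has a finite Galois cover on which the monodromy group is torsion-free. Let $Y$ be a smooth projective compactification of this cover, with simple normal crossing boundary, which maps to $(\mathbb P^1)^{m+1}$. A loop around a boundary divisor maps to a product of powers of commuting full twists. It acts with finite order because $\theta$ does, and so it acts trivially. Hence $\cV$ extends to $Y$. By functoriality, $s_k(\cV)$ descends to $U$, is independent of the choices, and is invariant under affine transformations of $\mathbb C$.

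Let $\Phi$ be the value of $s_k(\cV)$ on the vector field $\partial/\partial t$. Over a general point of one of the divisors $z_i=z_j$ or $z_i=\infty$, the variety $Y$ is obtained by extracting a root of a local equation. There $\partial/\partial t$ lifts to a holomorphic vector field tangent to the boundary, so $\Phi$ has no pole along these divisors. By affine invariance, $\Phi$ is therefore a homogeneous polynomial of degree $k$ in the variables $u_i=1/(t-z_i)$.

Keeping $X_0$ and $X_\infty$ fixed, write $\Phi=\Phi(X_1,\dots,X_m;u_1,\dots,u_m)$. It is multilinear in the classes of the $X_i$ in the complexified Grothendieck ring $R$ of $\cZ$. On a divisor of $Y$ dominating $z_i=z_j$, the local system agrees, after a further finite cover, with the one in which these two points are replaced by a single point labelled $X_i\otimes X_j$. Thus setting $u_i=u_j$ in $\Phi$ amounts to multiplying the two labels.

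Now add $n>k$ further points with labels $y_1,\dots,y_n\in R$. Set each new variable equal to $u_1$ or $u_2$, and take the alternating sum over the $2^n$ choices. The result is zero, since every monomial of degree $k$ omits one of the new variables. It follows that $\Phi$, as a linear function of $X_1\otimes X_2\in R\otimes R$, vanishes on $I^n$, where $I$ is the ideal generated by the elements $y\otimes1-1\otimes y$. The algebra $R$ is semisimple, so $I^n=I$. Repeating this for the other labels gives
\[
\Phi(X_1,\dots,X_m;u)=\Phi(X_1\otimes\cdots\otimes X_m,\one,\dots,\one;u)=0,
\]
because the last local system has finite monodromy.

This holds for every $k$, so each of the one-forms vanishes on $\partial/\partial t$. Any of the points may play the role of $t$. Hence the one-forms vanish, and Theorem~\ref{spectral} applies.
\end{proof}

\section{Norms on the double}\label{norms}

In this section, we construct a multiplicative norm on $\cZ$. We then adjoin a letter which behaves like a projective lattice over an order.

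\subsection{A multiplicative norm}
We begin with a fact from invariant theory.

\begin{lemma}\label{git}
Let $T_1,\dots,T_r$ be mixed tensors on a finite collection of finite-dimensional $\Qp$-spaces. Suppose that every complete contraction of a tensor product of copies of the $T_j$ lies in $\Zp$. Then the spaces have bases in which each $pT_j$ is integral.
\end{lemma}

\begin{proof}
Choose any bases, and let $O_F$ be the ring of integers of a $p$-adic field containing the entries of the $T_j$. Let $\phi$ be a polynomial over $O_F$ which is invariant under the product of the general linear groups and has degree $m_j$ in the $j$-th tensor. Its polarization is an $O_F$-combination of complete contractions \cite{DP}. Thus $\phi(T)\prod m_j!$ is integral, and so is $\phi(pT)$.

Consider the schematic closure over $O_F$ of the orbit of $pT$. If its special fiber were empty, then $1/p$ would be an invariant function on it. By geometric reductivity \cite{Ses}, a power of $1/p$ would then be the restriction of an invariant polynomial, which is impossible. The closure is flat with nonempty special fiber, so it has a $\Zp$-point, and this point may be taken in the dense orbit.
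\end{proof}

\begin{proposition}\label{exist}
Over $K$, there are a norm on $\cZ$ and a nonzero $\delta\in O$ such that
\begin{equation}\label{mult}
\|f\otimes g\|=\|f\|\|g\|\ \text{ for all }f,g,\qquad\text{and}\qquad \inf_{f\ne0}\frac{|f|_*}{\|f\|}=|\delta|.
\end{equation}
\end{proposition}

\begin{proof}
We first work over $\Qp$. For a word $X$, let $V_X=\Hom(\one,X)$, so that $V_X^*=\Hom(X,\one)$. A tangle $X_1\otimes\cdots\otimes X_r\to Y_1\otimes\cdots\otimes Y_s$ defines a multilinear form on the $V_{X_i}$ and the $V_{Y_j}^*$. We call $N^{r+s}$ times this form a \emph{tangle tensor}. Contracting a pair of indices inserts the projection onto the invariants of a word, and $N^2$ times this projection is an integer combination of tangles. By Proposition~\ref{integral}, all complete contractions of tangle tensors are integral. Enumerate the tangle tensors. For each $j$, Lemma~\ref{git} gives bases of the $V_X$ in which $p$ times each of the first $j$ tensors is integral.

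We claim that these bases and their duals can be chosen to be bounded as $j\to\infty$. Let $\Gamma=\prod\GL(\Hom(c,a\otimes b))$, where $a,b,c$ run over the simple objects. It contains the central torus $T$ of elements $(\lambda_a\lambda_b\lambda_c^{-1})$. Consider the $\Gamma$-orbit of the associativity constraint of $\cZ$ and its inverse. Each point in its closure again defines a fusion category, because the pentagon axiom is a closed condition and rigidity is expressed by the nonvanishing of the invariants $(\dim a)^{-2}$. By Ocneanu rigidity \cite[Theorem 2.31]{ENO}, the stabilizer in $\Gamma/T$ of each such point is finite. Hence the orbit is closed, and the orbit map from $\Gamma/T$ is finite.

Up to fixed scalars, the entries of the associativity constraint and of its inverse in the $j$-th bases are entries of finitely many tangle tensors, so they are bounded. It follows that the bases of the spaces $\Hom(c,a\otimes b)=V_{a\otimes b\otimes c^*}$ are bounded modulo $T$. Rescaling each letter $a$ by $\lambda_a$ and its formal dual by $\lambda_a^{-1}$ changes no tangle tensor. We may thus assume that these bases and their duals are bounded. For any word $X$, the spaces $V_X$ and $V_X^*$ are spanned by diagrams whose vertices lie in the $\Hom(c,a\otimes b)$ and their duals. The bounds on the corresponding tangle tensors now give the claim.

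The bounded sequences of bases define bases over $K$ in which $p$ times every tangle tensor is integral. Let $\cS_0$ be the $O$-span of all diagrams made from tangles and from $N$ times the basis vectors of the $V_X$ and $V_X^*$. A closed diagram has value in $p^{-1}O$. So do all its powers, and hence $\cS_0(\one,\one)=O$. The gauge of $\cS_0$ is therefore a norm on $\cZ$, and it satisfies $|f|_*\ge|N|^2\|f\|$. This inequality persists for every smaller norm.

By Zorn's lemma, there is a minimal norm below this one. The formula $f\mapsto\lim\|f^{\otimes n}\|^{1/n}$ defines a norm on $\cZ$, since the braiding reorders tensor factors isometrically. By minimality, $\|f^{\otimes n}\|=\|f\|^n$. If $\|f\|=1$, then $g\mapsto\lim\|f^{\otimes n}\otimes g\|$ is also a norm on $\cZ$. Minimality now gives $\|f\otimes g\|=\|g\|$.
\end{proof}

Fix a norm satisfying \eqref{mult}, and let $\cS(X,Y)$ be its unit balls. The modules
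\[
\cJ(X,Y)=\{f:|f|_*\le|\delta|\}
\]
form a tensor ideal of $\cS$ which contains morphisms of norm arbitrarily close to $1$. Note that $\cJ(X,Y)$ is the dual lattice of $\cS(Y,X)$ for the pairing $\delta^{-1}\tr$.

\begin{lemma}\label{density}
Let $f_1,\dots,f_s:X\to\one$ be orthonormal, and let $j_1,\dots,j_s\in\cJ(Y,\one)$. Then there is $y\in\cJ(Y,X)$ with $f_iy=j_i$ for all $i$. In particular, the tensor ideal of $\cS$ generated by any morphism of norm $1$ contains $\cJ$.
\end{lemma}

\begin{proof}
The lemma is dual to the assertion that $V_X\otimes V_Y\to V_{X\otimes Y}$ is an isometry for all $X$ and $Y$, which we now prove. By \eqref{mult}, a functional of norm at most $1$ on $V_X$ is given by a morphism of norm at most $|\delta|^{-1}$. Hence this map shrinks norms by a factor of at most $|\delta|^{-2}$.

Suppose that $v,v'\in V_X$ are orthonormal, and let $x=v\otimes v'-v'\otimes v$. Binary forms over $O/\m$ factor into linear forms, so the vectors $v^{\otimes i}\otimes v'^{\otimes(n-i)}$ are orthonormal by multiplicativity. Up to a braid, $x^{\otimes n}$ is the image of an element of $V_{X^{\otimes n}}\otimes V_{X^{\otimes n}}$. If $x\equiv0$, then this element is congruent to
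\[
\sum_i\pm\binom ni\big(v^{\otimes i}\otimes v'^{\otimes(n-i)}\big)\otimes\big(v^{\otimes(n-i)}\otimes v'^{\otimes i}\big),
\]
which has norm $1$. This would give $\|x\|^n\ge|\delta|^2$ for all $n$, a contradiction. Thus $x\not\equiv0$.

If the assertion fails, there is a relation $\sum_{i=1}^sv_i\otimes w_i\equiv0$ with the $v_i$ orthonormal and $\|w_i\|=1$. Choose one with $s$ minimal, over all $X$ and $Y$. Tensoring with $w_1$ and using the braiding gives $\sum_{i\ge2}v_i\otimes(w_i\otimes w_1-w_1\otimes w_i)\equiv0$. By minimality, $w_i\otimes w_1\equiv w_1\otimes w_i$, and so $w_i\equiv a_iw_1$ for scalars $a_i$, with $a_1=1$. Then $(\sum a_iv_i)\otimes w_1\equiv0$, contrary to multiplicativity.
\end{proof}

\subsection{A projective object}
The ideal $\cJ$ might not contain the identity of any nonzero object. We remedy this as follows.

\begin{theorem}\label{projective}
One can adjoin a letter $P$, representing a nonzero object of $\cZ$, together with its formal dual, and extend the norm so that \eqref{mult} still holds and $1_P\in\cJ$.
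\end{theorem}

The object $P$ will be an injective envelope of $\one$. As in Hamana's construction for operator systems \cite{Ham}, it is obtained from minimal seminorms.

Let $\eta:\one\to X$ be a morphism in $\cZ$. A family of seminorms on the spaces $\Hom(W,X)$, for words $W$, is \emph{admissible} if $\|xy\|\le\|x\|\|y\|$ for morphisms $y$ between words and $\|\eta f\|=\|f\|$ for $f:W\to\one$. We call $(X,\eta)$ \emph{tight} if it is equipped with a minimal admissible family which consists of norms. Every admissible family dominates a minimal one. The null vectors of the latter define a subobject of $X$, and the quotient is tight.

We must bound the size of tight objects. By a \emph{subfunctor} of $\Hom(-,X)$, we mean a family of $O$-submodules which is closed under precomposition with $\cS$. Its \emph{norm} is the supremum of the norms of its elements. Write $\cS_1=\cS(-,\one)$ and $\cJ_1=\cJ(-,\one)$.

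\begin{lemma}\label{volume}
There is a nonnegative function $\vol$, defined on those quotients of one subfunctor by another which are killed by some $\pi^t$, with the following properties. It is additive in short exact sequences, $\vol(\cS_1/\cJ_1)=0$, and $\vol(\bX/\pi^t\bX)=t\dim X$ whenever each $\bX(W)$ is bounded and spans $\Hom(W,X)$.
\end{lemma}

\begin{proof}
Let $\ell$ be the additive length function on $O$-modules with $\ell(O/\pi^t)=t$ \cite{NR}. Let $R$ be a sum of letters isomorphic to the regular $D(H)$-module. For $W'=R\otimes W^{\otimes m}$, we have $\dim\Hom(W',X)=\dim X\cdot\dim\Hom(W',\one)$. Evaluating at $W'$ and applying $\ell/\dim\Hom(W',\one)$ therefore gives a function with the first and third properties. We will show that its value on $\cS_1/\cJ_1$ can be made arbitrarily small. An ultralimit then gives $\vol$.

Take $f\in\cJ(W,\one)$ with $\|f\|$ close to $1$. By Lemma~\ref{density}, there is $y\in\cJ(W,W\otimes W)$ with $(f\otimes f)y=\lambda f$ and $|\lambda|=\|f\|^2$. Then $u=(1\otimes f)y\in\cJ(W,W)$ satisfies $fu=\lambda f$. Let $u_i$ denote $u$ acting on the $i$-th copy of $W$ in $W'$. These operators commute. The sum of their joint generalized eigenspaces in $\Hom(W',\one)$ on which no eigenvalue equals $\lambda$ has relative dimension at most $(1-1/\dim W)^m$.

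For generic $a_i\in O$, the eigenvalues of $u'=a_0\delta+\sum a_iu_i$ have absolute value at least $|\delta|$ on this subspace and at least $|\lambda|$ on the remaining generalized eigenspaces. Since $\cS_1(W')u'\subset\cJ_1(W')$, the value in question is at most $-\log|\lambda|-(1-1/\dim W)^m\log|\delta|$.
\end{proof}

In the next two lemmas, $(X,\eta)$ is tight and $\bX$ is its family of unit balls.

\begin{lemma}\label{slope}
Let $\bY\subset\bX$ be a subfunctor of norm $1$. For all small $t>0$, the subfunctor $\{f:\eta f\in\bY+\pi^t\bX\}$ of $\cS_1$ has norm $1$.
\end{lemma}

\begin{proof}
Put $\bX_t=\bX+\pi^{-t}\bY$, and let $e^{\lambda(t)}$ be the norm of $\mathbf I_t=\{f:\eta f\in\bX_t\}$. We must show that $\lambda(t)=t$ for small $t$. The function $\lambda$ is nondecreasing and $1$-Lipschitz, with $\lambda(0)=0$. For $t>0$, the gauge of $\bX_t$ cannot be admissible, by minimality, so $\lambda(t)>0$. By Lemma~\ref{density}, $\mathbf I_t$ lies between $\pi^{-\lambda(t)}\m\cJ_1$ and $\pi^{-\lambda(t)}\cS_1$.

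Let $v(t)=\vol(\bX_t/\bX)$ and $0<\epsilon\le t$. The sum of $\bX_{t+\epsilon}$ and $\pi^{-\epsilon}\bX_{t-\epsilon}$ is $\pi^{-\epsilon}\bX_t$, and their intersection contains $\bX_t$. Therefore,
\begin{align*}
v(t+\epsilon)+v(t-\epsilon)-2v(t)&=\vol\big((\bX_{t+\epsilon}\cap\pi^{-\epsilon}\bX_{t-\epsilon})/\bX_t\big)\\
&\ge\vol\big((\mathbf I_{t+\epsilon}\cap\pi^{-\epsilon}\mathbf I_{t-\epsilon})/\mathbf I_t\big)\\
&=\min\{\lambda(t+\epsilon)-\lambda(t),\ \epsilon-\lambda(t)+\lambda(t-\epsilon)\}.
\end{align*}
Thus $v$ is convex, and letting $\epsilon\to0$ shows that $\lambda'\in\{0,1\}$ almost everywhere.

Choose $t_0$ so that the slope of $v$ varies by less than $1/3$ on $(0,t_0)$. In this range, if $\lambda$ increases by at most $\epsilon/3$ on an interval of length $\epsilon$, then by the inequality it does so on the next such interval. Hence, if $\lambda'(t_1)=0$ for some $t_1<t_0$, then $\lambda'\le1/3$ on $(t_1,t_0)$, and so $\lambda$ is constant there. This cannot happen for arbitrarily small $t_1$, because $\lambda(t_0)>0$. It follows that $\lambda'=1$ almost everywhere near $0$.
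\end{proof}

\begin{lemma}\label{bounded}
For each letter $Y$, we have $\dim\Hom(Y,X)\le\dim Y$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_s:Y\to X$ be orthonormal, and let $\bY\subset\bX^s$ be the subfunctor generated by $(x_1,\dots,x_s)$. Its image in $(\bX/\pi^t\bX)^s$ is a quotient of $\cS(-,Y)/\pi^t$, so it has volume at most $t\dim Y$. We show by induction on $s$ that the volume is at least $st$ for small $t$.

If the first projection of $\bY$ has norm less than $1$, it lies in $\pi^t\bX$ for small $t$. Otherwise, Lemma~\ref{slope} applies to it. In either case, for small $t$ the elements of $\bY$ with first coordinate in $\eta\cS_1+\pi^t\bX$ form a subfunctor of norm $1$. Treating the other coordinates in turn, we find $t>0$ such that $\bY+\pi^t\bX^s$ contains elements $(\eta f_1,\dots,\eta f_s)$ of norm arbitrarily close to $1$.

Expand the $f_i$ in an orthonormal basis and apply Lemma~\ref{density}. This shows that the module of all $a\in O^s$ with $a\otimes\eta\cJ_1\subset\bY+\pi^t\bX^s$ contains vectors of norm arbitrarily close to $1$. An orthonormal basis for its gauge thus includes a vector $a$ of norm $1$, and the module contains $\m a$. After changing the $x_i$ by an element of $\GL_s(O)$, we may assume that $a=(1,0,\dots,0)$.

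The image of $a\otimes\m\eta\cJ_1$ in $(\bX/\pi^t\bX)^s$ has volume $t$, and it is killed by the projection onto the last $s-1$ coordinates. The same holds for every smaller $t$, which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{projective}]
The unit object is tight. By Lemma~\ref{bounded}, there is a tight object $(P,\eta)$ of maximal dimension.

We first show that if $f:\one\to W$ has norm $1$, then $\eta=bf$ for some $b:W\to P$ with $\|b\|\le1$. The quotient seminorms on the pushout $(P\oplus W)/(\eta,-f)$ are admissible, since $\|fh\|=\|f\otimes h\|=\|h\|$ for every morphism $h$ with target $\one$. Let $P'$ be a tight quotient of the pushout. The map $P\to P'$ is isometric by minimality, and so it is an isomorphism by the choice of $P$. We take $b$ to be the composite $W\to P'\cong P$.

Next, take $j\in\cJ(\one,W)$ of norm close to $1$. The functional $\eta g\mapsto\delta^{-1}gj$ on $\eta\Hom(W,\one)$ has norm at most $1$. Extend it to $\Hom(W,P)$ with the same bound, and write the extension as $x\mapsto\delta^{-1}\tr(ax)$ with $a:P\to W$. Then $a\eta=j$, and $ax\in\cJ$ for every $x:W'\to P$ of norm at most $1$. Choose $b:W\to P$ with $bj=\eta$ and $\|b\|\le\|j\|^{-1}$. The endomorphism $ba-1$ of $P$ kills $\eta$, and its operator norm on the spaces $\Hom(W',P)$ is at most $\|j\|^{-1}$.

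Let $L$ be the set of endomorphisms of $P$ which kill $\eta$ and have operator norm at most $1$. It is a free $O$-module of finite rank. For $e\in L$, the map $1+e$ is isometric by minimality, so it is invertible. Hence the eigenvalues of elements of $L$ lie in $\m$. The nonleading coefficients of the characteristic polynomial are thus polynomial functions on $L$ with coefficients in $\m$, and so they are bounded by a constant less than $1$.

If $\|j\|$ is close enough to $1$, it follows that the eigenvalues of $ba-1$ lie in $\m$. By the Cayley--Hamilton theorem, $(ba)^{-1}$ then has operator norm at most $\|j\|^{-\dim P}$. Replacing $b$ by $(ba)^{-1}b$ and letting $\|j\|\to1$, we obtain maps $a_n:P\to W_n$ and $b_n:W_n\to P$ with
\[
b_na_n=1_P,\qquad a_mb_n\in\pi^{-\epsilon_n}\cJ,\qquad\epsilon_n\to0 .
\]

Their duals and tensor products, which we denote by the same symbols, exhibit each new word as a retract of old words. For a morphism $f$ between new words, set $\|f\|=\lim\|a_nfb_n\|$. The limit exists because $a_mfb_m=(a_mb_n)(a_nfb_n)(a_nb_m)$. The axioms for a norm and \eqref{mult} pass to the limit. Finally, for $f\in\End(P)$ we have $\tr f=\tr\big((a_nfb_n)(a_nb_n)\big)$, so $|\tr f|\le|\delta|\|f\|$. Thus $1_P\in\cJ$.
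\end{proof}

From now on, words may involve $P$ and $P^*$. Those which do are called \emph{projective}; their identity morphisms lie in $\cJ$. Lemma~\ref{density} remains valid, since its proof uses only \eqref{mult}.

\section{Self-dual orders}\label{selfdual}

We now extend the norm along the chain $D(H)\supset H\supset K$. Let $B$ be $H$ or $K$, and let $B'$ be the preceding term. A \emph{$B$-norm} is a family of seminorms on the spaces $\Hom_B(X,Y)$, for words $X$ and $Y$, with the following properties: it is submultiplicative for composition, it satisfies $\|1_U\otimes f\|\le\|f\|$, it is at most the chosen $B'$-norm on $B'$-linear maps, and it is the absolute value on $\End(\one)$. As before, the seminorms are norms. The $D(H)$-norm is the one given by Theorem~\ref{projective}. An $H$-norm also satisfies $\|f\otimes1_U\|\le\|f\|$, since $c_{U,-}$ conjugates $1_U\otimes f$ to $f\otimes1_U$.

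Such norms exist. Indeed, $\Hom_B(X,Y)=\Hom_{B'}(X,Y\otimes L)$, where $L=\Hom_B(B',K)$, and composition is induced by the product of $L$. We have $L=\one\oplus L'$, where $L'$ is isomorphic over $B'$ to a sum of letters. (For $B=K$, this holds because $L$ is the restriction of the $D(H)$-module coinduced from the trivial $H^*$-module.) Write $f=(f_0,f_1)$ accordingly. Then $\max(\|f_0\|,C\|f_1\|)$ is a $B$-norm for large $C$.

Using Zorn's lemma, we choose a minimal $H$-norm and then a minimal $K$-norm. For each of the three algebras $B$, let $\cM_B$ be the category whose morphisms are the unit balls, with direct sums and summands adjoined. It is a Krull--Schmidt category because $O$ is henselian. An object is \emph{projective} if it is a summand of a sum of projective words. Every morphism is the direct sum of an isomorphism and a morphism in the radical of the category. We call it \emph{split} if this radical part is congruent to $0$.

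The next lemma adapts an argument from \cite{KMMZ,CST} to a category which is not yet known to be finite. Let $w$ be the direct sum of $\one$ and all the letters.

\begin{lemma}\label{stationary}
Let $Q_i$ be the indecomposable projective objects of $\cM_{D(H)}$.
\begin{enumerate}
\item There are $r_i>0$ such that $\sum r_i\dim Q_i<\infty$ and $\sum r_i[w\otimes Q_i]=\dim w\sum r_i[Q_i]$, as formal sums of indecomposable objects.
\item Let $f$ be a morphism of $\cM_B$, and let $g$ be the radical part of $1_{Q_i}\otimes f$. Then $1_U\otimes g$ lies in the radical for every word $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the Markov chain which moves from $Q_i$ to a summand of $w\otimes Q_i$, chosen with probability proportional to its dimension. It is irreducible, because $1_{Q_i}$ generates $\cJ$ by Lemma~\ref{density}. For (1), it suffices to show that the chain is positive recurrent.

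Choose a state $Q$ with a morphism $f:Q\to\one$ of norm $1$; some summand of $P\otimes P^*$ will do. Let $X$ be projective, and let $f_1,\dots,f_s$ be an orthonormal basis of $\Hom(X,\one)$. Lemma~\ref{density} gives $y_i:Q\to X$ and $y_i':X\to Q$ such that $f_ly_i$ is $f$ for $l=i$ and $0$ otherwise, and $fy_l'=f_l$. The endomorphism ring of $Q$ is local, so the matrix $(y_l'y_i)$ is invertible. Thus $Q$ occurs at least $s$ times in $X$. For $X=w^{\otimes n}\otimes Q$, we have $s\ge(\dim w)^{n-1}/N$, because $w$ contains every simple object. The return probabilities to $Q$ are therefore bounded below, which proves (1).

For (2), let $\nu(f)$ be the dimension of the target of the radical part of $f$. Then $\nu(1_U\otimes f)\le\dim U\cdot\nu(f)$, with equality exactly when the radical part of $f$ stays in the radical after tensoring with $U$. By (1),
\[
\sum r_i\,\nu(1_{w^{\otimes n}}\otimes1_{Q_i}\otimes f)=(\dim w)^n\sum r_i\,\nu(1_{Q_i}\otimes f)<\infty .
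\]
Hence equality holds term by term. Every word is a summand of some $w^{\otimes n}$, so the result follows.
\end{proof}

\begin{proposition}\label{finite}
Every $Q_i$ is a summand of $G=P^*\otimes w$.
\end{proposition}

\begin{proof}
The pairing $\delta^{-1}\tr$ is perfect on morphisms between projective objects. Choose an endomorphism $s$ of $Q_i$ which is dual, modulo $\m$, to the residue character of the local endomorphism ring. Then $\|s\|=1$, and $sx\equiv0$ for every radical morphism $x$ from a projective object to $Q_i$.

By Lemma~\ref{stationary}, the radical part of $1_P\otimes s$ generates a tensor ideal inside the radical. This ideal does not contain $1_P$, so $1_P\otimes s$ is split by Lemma~\ref{density}. It has norm $1$, and so it has a nonzero isomorphism as a summand. Since $w$ contains every simple object, there is a morphism $x:w\to P\otimes Q_i$ of norm $1$ with $(1\otimes s)x\not\equiv0$. Bending gives $x':G\to Q_i$ with $sx'\not\equiv0$. Hence $x'$ is not in the radical.
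\end{proof}

Consequently, every projective object of $\cM_B$ is a summand of a sum of copies of $G$. Let $A_B=\cM_B(G,G)$.

\begin{theorem}\label{model}
Let $B$ be $H$ or $K$.
\begin{enumerate}
\item If $f$ is a morphism between projective objects of $\cM_B$ and $Q$ is a projective word, then $1_Q\otimes f$ is split.
\item There is a nonzero $\gamma_B\in O$ such that $|f|_*\ge|\gamma_B|\|f\|$ for all $B$-linear maps $f$ between words, with equality if the source of $f$ is projective. Here $|f|_*$ is computed with the $B$-norm.
\end{enumerate}
\end{theorem}

\begin{proof}
By the ideal generated by a morphism $g$, we mean the span of the composites $\phi(1_U\otimes g)\psi$ in $\cM_B$.

(1) Let $g:X\to Y$ be the radical part of $1_Q\otimes f$, and let $\cI$ be the ideal it generates. By Lemma~\ref{stationary}, $\cI$ lies in the radical. Any $\psi:G\to U\otimes X$ factors through the evaluation $G\otimes G^*\otimes U\otimes X\to U\otimes X$, and $G\otimes G^*\otimes U$ is projective in $\cM_{D(H)}$. Thus $\cI(G,G)$ is spanned by composites $\phi(1_G\otimes g)\psi$, and it is finitely generated over $O$. It follows that $\cI(G,G)^n\subset\pi^tA_B$ for some $n$ and some $t>0$.

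The family $\sum_{i\ge0}\pi^{-it/n}\cI^i$, where $\cI^0=\cM_B$, is closed under composition and under $1_U\otimes-$. Since $X$ and $Y$ are projective, $\cI^i(G,G)=\cI(G,G)^i$. The $(G,G)$-component of the family is therefore a bounded ring, so its $(\one,\one)$-component is $O$. Its gauge is thus a $B$-norm, for which $g$ has norm less than $1$. By minimality, $g\equiv0$.

(2) The formula $f\mapsto\|1_P\otimes f\|$ defines a $B$-norm, as one sees by braiding $P$ past $U$. By minimality, $\|1_P\otimes f\|=\|f\|$. If $\|f\|=1$, then $1_{P\otimes P}\otimes f$ is split of norm $1$, so it has a nonzero isomorphism as a summand.

Consider the finite Markov chain given by tensoring with $w$ on the indecomposable projective objects of $\cM_B$. Decomposing $\sum r_i[Q_i]$ in $\cM_B$ gives a stationary measure of full support, so no state is transient. For any states $X$ and $Y$, there is a morphism $X\to w\otimes Y$ of norm $1$, because $w$ contains every simple $B$-module. By the previous paragraph, some state can be reached from both $X$ and $Y$. Hence the chain is irreducible.

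It follows that the ideal generated by any $f$ of norm $1$ contains $1_G$. Taking a left partial trace shows that $|1_U\otimes f|_*\le|f|_*$, and so $|1_G|_*\le|f|_*$. The reverse inequality is clear when the source of $f$ is projective. We choose $\gamma_B$ with $|\gamma_B|=|1_G|_*$.
\end{proof}

\section{The derivative of the twist}\label{derivative}

Let $d:O\to\Omega=\Omega^1_{O/\Z}$ be the universal derivation. In this section, we prove the identity on which Theorem~\ref{main} rests.

\begin{theorem}\label{dtheta}
For every simple $D(H)$-module $V$, we have $N\,d\theta_V=0$ in $\Omega$.
\end{theorem}

We write $\cC=\cM_H$ and $\cM=\cM_K$, and take the objects to be words. We also put
\[
\alpha=\gamma_H,\qquad\beta=N/\alpha,\qquad\gamma=\gamma_K .
\]

\subsection{Averaging}
Derivatives of morphisms will lie in the following modules. Let $\cC_\Omega(X,Y)$ consist of the families $\xi$ of $O$-linear maps $\cC(Q,X)\to\cC(Q,Y)\otimes\Omega$, written $q\mapsto\xi q$, which are natural in the projective word $Q$. There is a natural map $\cC(X,Y)\otimes\Omega\to\cC_\Omega(X,Y)$, and it is bijective if $X$ is projective. By duality, $\xi$ determines $1_U\otimes\xi\otimes1_{U'}$, with
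\[
(1\otimes\xi\otimes1)(1\otimes q\otimes1)=1\otimes\xi q\otimes1 .
\]

Every morphism from a projective word to $U\otimes X\otimes U'$ factors through some $1\otimes q\otimes1$. Identities which are linear in $\xi$ may therefore be checked on the elements $\xi q$. In particular, the interchange law, the equality of left and right duals, and the naturality of $c_{V,-}$ hold for $\xi$. Thus $\cC\oplus\cC_\Omega$ is a pivotal category in which $\cC_\Omega$ is an ideal of square zero.

For $B=H$ or $K$, let $\cN_B(X,Y)$ consist of the families
\[
z_Q\in\cM_B(X\otimes Q,Y\otimes Q)\otimes\Omega
\]
which are natural in the projective word $Q$ with respect to $\cM_B$. These can be composed with morphisms of $\cC$. We set $(1_U\otimes z)_Q=1_U\otimes z_Q$ and $(z\otimes1_U)_Q=z_{U\otimes Q}$. An element $\xi\in\cC_\Omega(X,Y)$ gives the \emph{constant} family $\xi\otimes1_Q$.

\begin{proposition}\label{average}
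The scalars $\kappa_H=\beta$ and $\kappa_K=\alpha/\gamma^2$ lie in $O$. There are $O$-linear maps $E_B:\cN_B(X,Y)\to\cC_\Omega(X,Y)$ which commute with composition by morphisms of $\cC$ and with tensoring by $1_U$ on either side, and which send the constant family of $\xi$ to $\kappa_B\xi$.
\end{proposition}

\begin{proof}
We first consider natural families $z_Q\in\Hom_B(X\otimes Q,Y\otimes Q)$ with coefficients in $K$. Such a family extends uniquely to all $B$-modules $Q$, and in particular to the regular module $B$. Define $E^0z\in\Hom_H(X,Y)$ by
\[
\tr(f\,E^0z)=\tr\big((f\otimes1)z_B\big)\qquad\text{for all }f\in\Hom_H(Y,X).
\]
For $B=K$, this is averaging with the normalized integral of $H$. It commutes with tensoring on either side because left and right partial traces preserve $H$-linearity. For $B=H$, the family is given by an element of $\Hom_K(X,Y)\otimes H$, and $E^0$ applies the regular character to the second factor. It commutes with tensoring because the regular character is a two-sided integral of $H^*$. In both cases, $E^0$ commutes with composition by $H$-linear maps and multiplies constant families by $\dim B$.

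Now let $X$ be a projective word, and write $A=A_B$. Consider the $A$-bimodule $M_X=\cM_B(G,X\otimes G)\cong\cM_B(X^*\otimes G,G)$. It is projective on each side. We claim that it is projective as a bimodule. Let bars denote reduction modulo $\m$, and let $S$ and $S'$ be simple right $\bar A$-modules. Applying Theorem~\ref{model}(1) to a presentation of $S$ shows that $S\otimes_{\bar A}\bar M_X$ is projective. Hence
\[
\Ext^1_{\bar A\text{-}\bar A}\big(\bar M_X,\Hom_{O/\m}(S,S')\big)=\Ext^1_{\bar A}(S\otimes_{\bar A}\bar M_X,S')=0 .
\]
Every simple bimodule has this form, so $\bar M_X$ is a projective bimodule. The claim follows because $M_X$ is free over $O$ and idempotents lift.

Since $\cN_B(X,Y)=\Hom_{A\text{-}A}(M_X,M_Y\otimes\Omega)$, we obtain
\begin{equation}\label{basechange}
\cN_B(X,Y)=\Hom_{A\text{-}A}(M_X,M_Y)\otimes\Omega .
\end{equation}

The simple bimodules over $A\otimes K=\End_B(G)$ are indexed by pairs $(U,U')$ of simple $B$-modules. For an endomorphism $z$ of a bimodule, let $\tau(z)$ be the sum of its traces on the multiplicity spaces, weighted by $\dim U\dim U'$. The multiplicity spaces of $M_X\otimes K$ are the $\Hom_B(U',X\otimes U)$, so in this case $\tau(z)=\tr(z_B)$. For the endomorphism of the free bimodule $A\otimes A$ given by $a\otimes b$, the value is $\tr(a)\tr(b)$, and this lies in $\gamma_B^2O$ by Theorem~\ref{model}(2). Since $M_X$ is projective, $\tr(z_B)\in\gamma_B^2O$ for every endomorphism $z$ of $M_X$.

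For $z\in\Hom_{A\text{-}A}(M_X,M_Y)$, it follows that $|E^0z|_*\le|\gamma_B|^2$ with respect to the $H$-norm. By Theorem~\ref{model}(2), $E_Bz=\alpha\gamma_B^{-2}E^0z$ lies in $\cC(X,Y)$. Taking $z$ to be the identity shows that $\kappa_B=\alpha\gamma_B^{-2}\dim B$ lies in $O$.

By \eqref{basechange}, this defines $E_B$ on $\cN_B(X,Y)$ when $X$ is projective. In general, set $(E_Bz)q=E_B(zq)$. The required properties follow from those of $E^0$.
\end{proof}

\subsection{Differentiating morphisms}
The next result is the step which uses the forgetful functor on $\Rep(H)$ in an essential way.

\begin{proposition}\label{derivation}
There are additive maps $\sD:\cC(X,Y)\to\cC_\Omega(X,Y)$ which satisfy the Leibniz rule for composition and for tensor products, and for which $\sD(af)=a\,\sD f+\alpha f\otimes da$ when $a\in O$.
\end{proposition}

\begin{proof}
For each word $X$, choose a basis $x_i$ of the lattice $\cM(\one,X)$ in the vector space $X$. Let $x^i$ be $\gamma$ times the dual basis. By Theorem~\ref{model}(2), $x^i\in\cM(X,\one)$. If $\phi\in\cM(X,Y)$ has matrix $(\phi_{ji})$ with respect to the bases $x_i$ and $y_j$, set
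\[
\partial\phi=\sum y_jx^i\otimes d\phi_{ji}\in\cM(X,Y)\otimes\Omega .
\]
Then $\partial$ satisfies the Leibniz rule for composition, and $\partial(a\phi)=a\,\partial\phi+\gamma\phi\otimes da$.

For a letter $U$, the map $\xi(\phi)=\partial(1_U\otimes\phi)-1_U\otimes\partial\phi$ is an $O$-linear derivation. Let $\omega_{U,X}=\sum\xi(x_i)(1_U\otimes x^i)$. We have $\sum\phi x_i\otimes x^i=\sum y_j\otimes y^j\phi$ in $\cM(\one,Y)\otimes\cM(X,\one)$, and $\sum x_ix^i=\gamma$. Therefore,
\begin{equation}\label{omega}
\gamma\,\partial(1_U\otimes\phi)=1_U\otimes\gamma\,\partial\phi+\omega_{U,Y}(1\otimes\phi)-(1\otimes\phi)\,\omega_{U,X}.
\end{equation}
Define $\omega_{U,X}$ for all words $U$ by $\omega_{\one,X}=0$ and
\begin{equation}\label{omega2}
\omega_{U\otimes U',X}=\omega_{U,U'\otimes X}+1_U\otimes\omega_{U',X}.
\end{equation}
By induction, \eqref{omega} holds for every word $U$.

For $f\in\cC(X,Y)$, put
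\[
(\nabla f)_Q=\gamma\,\partial(f\otimes1_Q)-\omega_{Y,Q}(f\otimes1_Q)+(f\otimes1_Q)\,\omega_{X,Q}.
\]
Applying $\gamma\partial$ to $(f\otimes1)(1\otimes\phi)=(1\otimes\phi)(f\otimes1)$ and using \eqref{omega} shows that $\nabla f\in\cN_K(X,Y)$. The map $\nabla$ satisfies the Leibniz rule for composition, and $\nabla(af)=a\nabla f+\gamma^2f\otimes da$. Moreover, \eqref{omega} and \eqref{omega2} give $\nabla(1_U\otimes f)=1_U\otimes\nabla f$ and $\nabla(f\otimes1_U)=\nabla f\otimes1_U$. Since $\kappa_K\gamma^2=\alpha$, the map $\sD=E_K\nabla$ has the desired properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dtheta}]
Regard $V$ as a letter. Write $c_U=c_{V,U}$ and $z_U=c_U^{-1}\sD c_U$. Apply $\sD$ to the naturality of $c_U$ with respect to a morphism $\phi$ of $\cC$. The terms involving $\sD\phi$ cancel, so $z_U$ is natural in $U$. Restricting to projective words gives $z\in\cN_H(V,V)$. Let $e=E_Hz$. Differentiating $c_{U\otimes Q}=(1\otimes c_Q)(c_U\otimes1)$, we get
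\[
z_{U\otimes Q}=z_U\otimes1_Q+(c_U^{-1}\otimes1)(1_U\otimes z_Q)(c_U\otimes1).
\]
Applying $E_H$ in the variable $Q$ gives $e\otimes1_U=\beta z_U+c_U^{-1}(1_U\otimes e)c_U$. That is,
\begin{equation}\label{inner}
\beta\,\sD c_U=c_U(e\otimes1)-(1\otimes e)c_U .
\end{equation}

Next, $1+\sD:\cC\to\cC\oplus\cC_\Omega$ is a monoidal functor between pivotal categories. It preserves the pivotal structure up to a monoidal natural automorphism $1+\rho$, so that
\[
\sD(\ptr_Uf)=\ptr_U\big(\sD f+f(1\otimes\rho_U)\big),\qquad\rho_{U\otimes Q}=\rho_U\otimes1+1\otimes\rho_Q .
\]
Applying $E_H$ to the second equation gives $E_H\rho\otimes1_U=\beta\rho_U+1_U\otimes E_H\rho$. The two outer terms are equal by the naturality of $c_{U,-}$. Hence $\beta\rho_U=0$, and $\beta\sD$ commutes with partial traces.

We now apply $\beta\sD$ to $\theta_V1_V=\ptr_V(c_V)$. Using \eqref{inner} and the naturality relation $c_V(1\otimes e)=(e\otimes1)c_V$, we obtain
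\begin{align*}
1_V\otimes N\,d\theta_V&=\ptr_V\big(c_V(e\otimes1)\big)-\ptr_V\big((1\otimes e)c_V\big)\\
&=\theta_Ve-\ptr_V\big(c_V(1\otimes e)\big)\\
&=\theta_Ve-\ptr_V\big((e\otimes1)c_V\big)=0 .
\end{align*}
Evaluating this on a basis vector of the free module $\cC(P\otimes P^*\otimes V,V)$ gives $N\,d\theta_V=0$.
\end{proof}

\section{Exponents and twisted indicators}

It remains to read off the order of $\theta_V$ from its differential.

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $p^k$ divides $\exp(H)$, with $k\ge1$. Then a power of some $\theta_V$ is a primitive $p^k$-th root of unity $\zeta$, and $N\,d\zeta=0$ in $\Omega^1_{O/\Z}$ by Theorem~\ref{dtheta}.

This relation already holds in $\Omega^1_{R/\Z}$ for some finitely generated $\Zp$-subalgebra $R$ of $O$. Since $R$ is torsion-free and $p$ is not invertible in it, there is a $\Zp$-algebra map $R\to\Zp$. Thus $N\,d\zeta=0$ in $\Omega^1_{\Zp/\Z_p}$. By a theorem of Fontaine \cite[Th\'eor\`eme 1]{Fon}, the annihilator of $d\zeta$ in this module consists of the elements of valuation at least $k-1/(p-1)$. Hence
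\[
v_p(N)\ge k-\frac1{p-1}.
\]
Since $v_p(N)$ is an integer, $p^k$ divides $N$ if $p$ is odd, and it divides $2N$ if $p=2$.
\end{proof}

Now let $\tau$ be a Hopf automorphism of $H$ of order $r$, and put
\[
h^{[m,\tau]}=\sum h_1\tau(h_2)\cdots\tau^{m-1}(h_m).
\]
For $m$ divisible by $r$, the twisted Frobenius--Schur indicator of a character $\chi$ is $\nu_m(\chi,\tau)=\chi(\Lambda^{[m,\tau]})$, where $\Lambda$ is the normalized integral \cite{SV1}. The twisted exponent $\exp_\tau(H)$ is the least $k\ge1$ such that $h^{[kr,\tau]}=\varepsilon(h)1$ for all $h$ \cite{SV2}.

\begin{corollary}
The twisted exponent $\exp_\tau(H)$ divides $2\dim H$. The indicators $\nu_m(\chi,\tau)$ depend only on $m$ modulo $2r\dim H$, and they equal $\chi(1)$ when $m$ is divisible by $2r\dim H$.
\end{corollary}

\begin{proof}
The smash product $H\rtimes\langle\tau\rangle$ is a semisimple Hopf algebra of dimension $rN$, and in it $(h\tau)^{[m]}=h^{[m,\tau]}\tau^m$. By Theorem~\ref{main}, $h^{[2rN,\tau]}=\varepsilon(h)1$. The map $h\mapsto h^{[kr,\tau]}$ is the $k$-th convolution power of $h\mapsto h^{[r,\tau]}$, and all of the assertions follow.
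\end{proof}

\begin{remark}
Theorem~\ref{main} also holds for semisimple and cosemisimple Hopf algebras in positive characteristic. These lift to characteristic zero \cite{EG98}, and the identity $h^{[2N]}=\varepsilon(h)1$ passes to the reduction.
\end{remark}

\begin{remark}\label{two}
The factor $2$ enters only in the last step. Since $d(-1)=0$, the equation $N\,d\theta=0$ does not distinguish between $\theta^N=1$ and $\theta^N=-1$. What remains of Kashina's conjecture is to show that the second case does not occur.
\end{remark}

\end{document}
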